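\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,bm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\va}{\bm a}
\newcommand{\vf}{\bm f}
\newcommand{\vu}{\bm u}
\newcommand{\vv}{\bm v}
\newcommand{\vw}{\bm w}
\newcommand{\mF}{\bm F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title{The Optimal Generalization Error of Wide Two-Layer Networks with Unknown Features}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well a two-layer neural network can be learned when its hidden layer is unknown. The network has $k$ neurons in dimension $n$, and the number of Gaussian samples is proportional to the number $kn$ of hidden weights. We determine the limits of the mutual information and of the smallest generalization error that any algorithm can attain. Both are given by an explicit variational formula. It holds for regression and classification, for any square-integrable activation, and for any width that diverges at most polynomially in $n$, except widths $k\asymp n^{p-1}$ for which the $p$th Hermite coefficient of the activation is nonzero. In particular, it covers proportional width for all odd activations, where the answer had been predicted by the replica method. In that case, with output weights $\pm1$, no algorithm improves on a linear predictor until the sample size reaches an explicit multiple of $kn$, and there the error drops discontinuously.
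\end{abstract}

\section{Introduction}

Consider a training set $\cD_m=\{(y_i,\va_i)\}_{i=1}^m$ with inputs $\va_i\in\R^n$, whose labels come from a two-layer network with $k$ hidden neurons,
\begin{equation}\label{net}
\theta(\va)=\frac1{\sqrt k}\sum_{j=1}^k w_j\big[\sigma(\vf_j^\top\va)-\bar\sigma(\va)\big].
\end{equation}
The feature matrix $\mF=[\vf_1,\dots,\vf_k]$ is random and unknown to the learner. The known function $\bar\sigma(\va)=\E_{\vf}\,\sigma(\vf^\top\va)$ centers the network. It vanishes when $\sigma$ is odd and cancels when $\sum_jw_j=0$. Given $\theta$ and the inputs, the labels are independent and follow one of two models:
\begin{subequations}\label{labels}
\begin{align}
&y_i=\theta(\va_i)+\Delta\epsilon_i,\quad \epsilon_i\sim\mathcal N(0,1) &&\text{(regression)},\\
&\mathbb P(y_i=1)=1-\mathbb P(y_i=-1)=\varphi(\theta(\va_i)) &&\text{(classification)}.
\end{align}
\end{subequations}
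For a new pair $(y_{\rm new},\va_{\rm new})$, the optimal generalization error in the two models is
\begin{equation}
\cG_{n,\rm test}=\inf_{\hat y}\E\big(\theta(\va_{\rm new})-\hat y\big)^2
\qquad\text{and}\qquad
\cG_{n,\rm test}=\inf_{\hat y}\mathbb P(\hat y\neq y_{\rm new}),
\end{equation}
respectively. The infimum is over all functions of $(\cD_m,\va_{\rm new})$, and the expectation includes $\mF$. We also study the mutual information per hidden weight,
\[
\cI_n=I(\mF;\cD_m)/N,\qquad N=kn .
\]

The random feature model \cite{RR} draws the hidden layer at random and then freezes it. Dhifallah and Lu \cite{DL} computed its errors under a uniform Gaussian equivalence conjecture, by which the activation may be replaced by its affine part plus independent noise of variance $\mu_\star^2$. Behind that model lies a larger question: what is gained by learning the hidden layer, and from what sample size on?

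\subsection{Main Contribution}

We answer this question for wide networks when $m/N\to\alpha$, that is, when the numbers of samples and parameters are comparable. Theorem~\ref{main} gives the limits of $\cI_n$ and $\cG_{n,\rm test}$ through an explicit variational problem, and it assumes no conjecture. It applies to odd activations such as $\tanh$, $\operatorname{erf}$ and $\operatorname{sign}$ for all $1\ll k\ll n^2$, and hence at proportional width. It applies to the ReLU for $1\ll k\ll n$ and for $n\ll k\ll n^3$. It also extends to higher polynomial widths.

As an example, take regression with $k\asymp n$, an odd nonlinear activation and $w_j=\pm1$. Below an explicit threshold $\alpha_c\ge1$, the optimal error is $\mu_\star^2$, which is the error of the best linear predictor. At $\alpha_c$ it jumps down. For Lipschitz activations, $\alpha_c\to1$ as the noise vanishes, and the error above the threshold tends to zero. In this limit, learning the features is useless with fewer samples than parameters and essentially perfect with more.

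We do not fully solve the case where $k\asymp n^{p-1}$ and the $p$th Hermite coefficient is nonzero, for example the ReLU at proportional width. For that case we prove an exact reduction to a denoising problem and two-sided explicit bounds. At proportional width and small $\alpha$, we also prove an exact equivalence with a quadratic network (Theorem~\ref{resonant}).

\subsection{Related Work}

Gaussian equivalence for frozen features was proved under regularity conditions in \cite{HL,MS}. Its failure and repair at quadratic sample sizes are studied in \cite{Wen}. Such models are known to fit only low-degree polynomial components of the target \cite{MMM}.

For unknown features, the optimal error is known for one neuron \cite{GLM} and for a fixed number of neurons \cite{Aubin}. Schwarze \cite{Schwarze} predicted a specialization transition at $m\asymp kn$ by taking $k\to\infty$ after $n\to\infty$; see also \cite{Aubin,narrow}. At proportional width and $m\asymp n$, the network is equivalent to a noisy generalized linear model. This was conjectured in \cite{Cui} and proved in \cite{Camilli}. At proportional width and $m\asymp n^2$, the purely quadratic activation was solved in \cite{Maillard,Xu}.

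The closest work is that of Barbier, Camilli, Nguyen, Pastore and Skerk \cite{BCNPS}, who treat general activations at $k\asymp n$ and $m\asymp n^2$ with the replica method. Theorem~\ref{main} proves their prediction for Gaussian or spherical features when the second Hermite coefficient vanishes. To our knowledge, it is the first rigorous determination of the optimal error in this regime for a non-quadratic network. Training algorithms are a separate matter, studied for instance in \cite{MU,MZ}. We make no claim about computational efficiency.

Several ideas in the proof are borrowed. The passage from samples to a Gaussian channel follows the pattern of \cite{RP,GLM,Xu}. Lemma~\ref{interp} is a discrete form of adaptive interpolation \cite{BM} and of the Hamilton--Jacobi method \cite{Mourrat}. Lemma~\ref{single} is a spherical, mixed version of the rank-one tensor formula of \cite{Lesieur}. The fourth moment theorem was used for Gaussian equivalence in \cite{Wen}, and a reduction to rank one for slowly growing rank appears in \cite{BKR}.

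The proof rests on two further observations. First, each posterior sample is a typical draw from the prior, and this alone makes several samples jointly Gaussian on a new input, however they are correlated. Second, the neurons can be removed one at a time, in decreasing order of $|w_j|$, using a mismatched decoding bound \cite{Merhav}. This avoids any analysis of the $k\times k$ overlap matrix.

Section~\ref{results} states the assumptions and results, and Section~\ref{transition} describes the specialization transition. Section~\ref{details} proves the main theorem from a sequence of auxiliary results, whose proofs are in the appendix. Section~\ref{conclusion} lists open problems.

\section{Precise Performance Analysis}\label{results}

\subsection{Technical Assumptions}

Let $h_p$ denote the orthonormal Hermite polynomials. All limits are taken as $n\to\infty$.
\begin{enumerate}[label=A.\arabic*]
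\item The inputs are $\mathcal N(0,\bm I_n)$, the columns of $\mF$ are uniform on the unit sphere, and all are independent.
\item We have $k\to\infty$, $\log k=O(\log n)$ and $\alpha_n=m/N\to\alpha\in(0,\infty)$.
\item The vector $\vw$ is deterministic and known. Its empirical distribution converges weakly to the law of a variable $W$, and $\frac1k\sum_jw_j^2\to\E W^2=1$.
\item The activation is $\sigma=\sum_{p\ge0}\mu_ph_p$, with $\rho=\sum_{p\ge1}\mu_p^2\in(0,\infty)$.
\item In regression, $\Delta>0$. In classification, $\varphi:\R\to[0,1]$ is almost everywhere continuous and not almost everywhere constant.
\item For every $p\ge1$ with $\mu_p\ne0$, the ratio $k/n^{p-1}$ tends to $0$ or to $\infty$.
\end{enumerate}

\begin{remark}
Call a degree $p$ \emph{hidden} if $k/n^{p-1}\to0$. Hidden degrees are at least two. If instead $k/n^{p-1}\to\infty$, the degree-$p$ part of $\theta$ has at most $n^p=o(m)$ coefficients and can be estimated directly. Gaussian features and unknown output weights are treated in Remark~\ref{ext}.
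\end{remark}

\subsection{Uniform Gaussian Equivalence}

We regard $\theta$ as an element of $\cH=L^2(\mathcal N(0,\bm I_n))$, with inner product $(\cdot,\cdot)$. Let $B_r$ be an independent cylindrical Brownian motion on $\cH$, and define
\begin{equation}\label{side}
Y_r=\sqrt N\,r\,\theta+B_r,\qquad \Phi_n(i,r)=I(\theta;\cD_i,Y_r)/N .
\end{equation}
Thus $Y_r$ reveals $\theta$ in Gaussian white noise at signal-to-noise ratio $rN$, and $\cI_n=\Phi_n(m,0)$.

Let $U,V$ be independent standard Gaussians. For $e\in[0,\rho]$, generate a label $y$ by \eqref{labels} from the value $\sqrt{\rho-e}\,V+\sqrt e\,U$, and set
\[
\Psi(e)=I(U;y\mid V),\qquad \Psi^\dagger(s)=\sup_{e\ge0}\{\Psi(e)-se/2\}.
\]
In regression, $\Psi(e)=\frac12\log(1+e/\Delta^2)$, and we use this formula for all $e\ge0$. In classification, we set $\Psi(e)=\Psi(\rho)$ for $e>\rho$.

\begin{lemma}[Scalar Channel]\label{psi}
The function $\Psi$ is continuous and concave, vanishes at $0$, and is strictly increasing on $[0,\rho]$.
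\end{lemma}

The next result says that the samples can be traded for the Gaussian observation \eqref{side}. It plays the role of the conjecture in \cite{DL}, and it does not need A.6.

\begin{proposition}[Gaussian Equivalence]\label{equiv}
Under A.1--A.5, for every $r\ge0$,
\begin{equation}\label{hopf}
\Phi_n(m,r)=\inf_{s\ge0}\big\{\Phi_n(0,r+\alpha_ns)+\alpha_n\Psi^\dagger(s)\big\}+o(1).
\end{equation}
\end{proposition}

\subsection{Precise Analysis of the Network with Unknown Features}

For $q\in[0,1)$, let
\[
g(q)=\sum_{p\ \rm hidden}\mu_p^2q^p,\qquad c(q)=\frac12\log\frac1{1-q}-\frac q2 .
\]
For a measurable function $q:\R\to[0,1)$, put $\cE(q)=\E\big[W^2\{g(1)-g(q(W))\}\big]$, and define
\begin{equation}\label{formula}
\cI(\alpha)=\inf_{q(\cdot)}\Big\{\E\,c(q(W))+\alpha\Psi(\cE(q))\Big\}.
\end{equation}
One may think of $q(w)$ as the overlap achieved with a neuron of output weight $w$. The function $\cI$ is concave, so it is differentiable outside a countable set.

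\begin{theorem}\label{main}
Under A.1--A.6, we have $\cI_n\to\cI(\alpha)$. Suppose in addition that $\cI$ is differentiable at $\alpha$. Then, along every minimizing sequence in \eqref{formula}, $\cE(q)$ converges to the number $e^\star\in[0,\rho]$ determined by $\Psi(e^\star)=\cI'(\alpha)$. Moreover,
\[
\cG_{n,\rm test}\to
\begin{cases}
e^\star&\text{in regression},\\
\E\min(P,1-P)&\text{in classification},
\end{cases}
\]
where $P=\E_U\,\varphi(\sqrt{\rho-e^\star}\,V+\sqrt{e^\star}\,U)$.
\end{theorem}

The widths excluded by A.6 are partly covered by the following result.

\begin{theorem}\label{resonant}
Assume A.1--A.5, and let $k/n^{p_0-1}$ have a finite positive limit for some $p_0$ with $\mu_{p_0}\ne0$.
\begin{enumerate}[label=(\alph*)]
\item Every limit point of $\cI_n$ lies between \eqref{formula} and the value of \eqref{formula} with $g(q)$ replaced by $g(q)+\mu_{p_0}^2q^{p_0}$.
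\item Consider regression with $p_0=2$ and $|w_j|\le A$, and put $\tau=\sum_{p\ge3}\mu_p^2$. If $2\alpha A^2(\mu_2^2+\tau)<\Delta^2$, then
\[
\cI_n=\cI_n^{\rm quad}+\tfrac\alpha2\log(1+\tau/\Delta^2)+o(1).
\]
Here $\cI_n^{\rm quad}$ is the information for the activation $\mu_2h_2$ and noise variance $\Delta^2+\tau$, the model of \cite{Maillard,Xu}.
\end{enumerate}
\end{theorem}

\subsection{Application I: Regression Model}

When $|W|=1$, it suffices to take $q$ constant, as the proof of Theorem~\ref{main} shows. For regression this gives
\begin{equation}\label{reg}
\cI(\alpha)=\min_{0\le q<1}\Big\{c(q)+\frac\alpha2\log\Big(1+\frac{g(1)-g(q)}{\Delta^2}\Big)\Big\},
\end{equation}
and the optimal error is $g(1)-g(q^\star)$ at a minimizer $q^\star$. For an odd activation at proportional width, $g(q)=\sum_{p\ge3}\mu_p^2q^p$, and $g(1)$ is the constant $\mu_\star^2$ of \cite{DL}. For the ReLU with $k\ll n$,
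\[
g(q)=\frac{\sqrt{1-q^2}+q\arcsin q-1}{2\pi}.
\]
For the ReLU with $n\ll k\ll n^3$, one subtracts $q^2/(4\pi)$ from this function.

\subsection{Application II: Binary Classification Model}

Let the label be $\operatorname{sign}\theta(\va)$, flipped with probability $\nu\in[0,1/2)$. Theorem~\ref{main} gives
\[
\cG_{n,\rm test}\to\nu+\frac{1-2\nu}{\pi}\arccos\sqrt{1-e^\star/\rho}.
\]
The fully connected committee machine is the case $\sigma=\operatorname{sign}$, $w_j=1$ and $\nu=0$. It has $\rho=1$ and $g(q)=\frac2\pi(\arcsin q-q)$. Its learning curve was derived in \cite{Schwarze,Aubin} by sending $k\to\infty$ after $n\to\infty$. Theorem~\ref{main} establishes the curve for all widths $1\ll k\ll n^2$.

\section{The Specialization Transition}\label{transition}

The value $e^\star=g(1)$ means that nothing is learned about the hidden degrees. In regression, it is the error of the best polynomial built from the other degrees. The following corollary locates the point at which this level is beaten.

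\begin{corollary}
Assume A.1--A.6, $|W|=1$ and $g(1)>0$, and set
\[
\alpha_c=\inf_{0<q<1}\frac{c(q)}{\Psi(g(1))-\Psi(g(1)-g(q))}.
\]
Then $e^\star=g(1)$ for $\alpha<\alpha_c$, and $e^\star<g(1)$ for $\alpha>\alpha_c$. If $g''(0)=0$, then $\alpha_c\ge1$ and $e^\star$ jumps at $\alpha_c$. In regression with a Lipschitz activation and $\Delta\le1$,
\[
e^\star\le(1+g'(1))\,\Delta^{2-2/\alpha}.
\]
\end{corollary}

\begin{IEEEproof}
By definition, $\cI(\alpha)=\alpha\Psi(g(1))$ exactly when $\alpha\le\alpha_c$. Concavity gives $\Psi(e^\star)=\cI'(\alpha)\le\cI(\alpha)/\alpha$, and the first claim follows.

The denominator in $\alpha_c$ is the information that the label carries about a Gaussian component of variance $g(q)$, out of a total unknown variance $g(1)$. By data processing, it is at most $-\frac12\log(1-g(q)/g(1))$. If $g''(0)=0$, this is at most $-\frac12\log(1-q^3)$, which is at most $c(q)$ because $e^q\le1+q+q^2$ on $[0,1]$. Hence $\alpha_c\ge1$. The denominator is also $O(q^3)$, while $c(q)\ge q^2/4$. So for $\alpha$ in a bounded set, nonzero minimizers stay away from $0$, which gives the jump.

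For the last claim, take $q=1-\Delta^2$ in \eqref{reg} and use $\alpha\Psi(e^\star)\le\cI(\alpha)$. Here $g'(1)\le\sum_pp\mu_p^2<\infty$.
\end{IEEEproof}

\section{Technical Details: Analysis of the Network with Unknown Features}\label{details}

Throughout, $C$ denotes constants that do not depend on $n$.

\subsection{Technical Tool: Interpolation with a Gaussian Channel}

In this subsection, $\theta$ is any random element of a separable Hilbert space with $\|\theta\|\le C$. It is observed through some data $\cD$ and through $Y_r$ as in \eqref{side}, where $N\to\infty$. The normalizing constant of the posterior is
\[
Z_r=\E_{\theta'}\Big[p(\cD\mid\theta')\exp\big(\sqrt N(Y_r,\theta')-\tfrac{Nr}2\|\theta'\|^2\big)\Big],
\]
where $\theta'$ is drawn from the prior. We write $\langle\cdot\rangle$ for the average over independent posterior samples $\theta^1,\theta^2,\dots$. Let $\hat\theta_r$ and $\mathsf C_r$ be the posterior mean and covariance, and let $e(r)=\E\|\theta-\hat\theta_r\|^2$.

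We use the I-MMSE identity \cite{GSV} and the filtering equations \cite{LS}:
\begin{equation}\label{filter}
\partial_rI(\theta;\cD,Y_r)=\tfrac N2e(r),\qquad
d\hat\theta_r=\sqrt N\,\mathsf C_r\,d\bar B_r,\qquad
d\log Z_r=\tfrac N2\|\hat\theta_r\|^2dr+\sqrt N(\hat\theta_r,d\bar B_r).
\end{equation}
Here $\bar B$ is the innovation Brownian motion.

\begin{lemma}[Overlap Concentration]\label{overlap}
Suppose that $\E|\log Z_r-\E\log Z_r|=o(N)$ uniformly for bounded $r$. Let
\[
\delta(r)=\E\big\langle\big|(\theta^1,\theta^2)-\E\|\hat\theta_r\|^2\big|\big\rangle .
\]
Then $\int_0^R\delta(r)\,dr\to0$ for every $R$, at a rate that depends only on $N$, $C$, $R$ and the rate in the hypothesis.
\end{lemma}

\begin{lemma}[Interpolation]\label{interp}
Let $\alpha_n=m/N\to\alpha\in(0,\infty)$. For $0\le i\le m$, let $\Phi_n(i,\cdot)$ be a concave $C^1$ function on $[0,\infty)$ with $e(i,r)=2\partial_r\Phi_n(i,r)\in[0,C]$. Let $\Psi$ be continuous, concave and nondecreasing on $[0,\infty)$, and put
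\[
\varepsilon(i,r)=\big|N[\Phi_n(i+1,r)-\Phi_n(i,r)]-\Psi(e(i,r))\big| .
\]
If $\max_{i<m}\int_0^R\varepsilon(i,r)\,dr\to0$ for every $R$, then \eqref{hopf} holds.
\end{lemma}

\subsection{Network Model Analysis}

\subsubsection{Gaussian Equivalent Problem}

We first collect what is needed about the prior.

\begin{lemma}[Typical Networks]\label{typical}
Under A.1--A.4, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\E\big|\|\theta\|^2-\rho\big|\to0$.
\item There are sets $\cS_n\subset\cH$ with $\mathbb P(\theta\in\cS_n)\to1$ on which $\|\theta\|^2\to\rho$ uniformly. If $\theta^1,\dots,\theta^L\in\cS_n$ have a Gram matrix converging to $\Gamma$ along a subsequence, then $(\theta^1(\va),\dots,\theta^L(\va))$ converges in law to $\mathcal N(0,\Gamma)$ along it.
\item $\E|K(\theta)-\E K(\theta)|\to0$ uniformly over $1$-Lipschitz functions $K:\cH\to\R$.
\end{enumerate}
\end{lemma}

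Conditioning the prior on $\cS_n$ changes $\Phi_n(i,r)$ by $o(1)$, uniformly for $i=O(N)$ and bounded $r$. Indeed, the indicator of $\cS_n$ carries at most $\log2$ nats. The complement contributes at most $CN\,\E[(1+\|\theta\|^2)1_{\cS_n^c}]$, which is $o(N)$ by (i). The next two lemmas concern the conditioned prior. We write $e(i,r)$ and $\delta(i,r)$ for the quantities above with $\cD=\cD_i$.

\begin{lemma}[Free Energy Concentration]\label{conc}
The hypothesis of Lemma~\ref{overlap} holds for $\cD=\cD_i$, uniformly in $i\le m$.
\end{lemma}

\begin{lemma}[One More Sample]\label{cavity}
Consider any sequence of triples $(n,i,r)$, with $n\to\infty$, along which $\delta(i,r)\to0$ and $e(i,r)\to e$. Then
\[
N[\Phi_n(i+1,r)-\Phi_n(i,r)]\to\Psi(e).
\]
In classification, $\langle\varphi(\theta^1(\va_{\rm new}))\rangle$ also converges in law to $\E_U\varphi(\sqrt{\rho-e}\,V+\sqrt e\,U)$.
\end{lemma}

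These lemmas prove Proposition~\ref{equiv}. By Lemmas~\ref{overlap} and~\ref{conc}, $\max_i\int_0^R\delta(i,r)\,dr\to0$. The errors $\varepsilon(i,r)$ are bounded, and by Lemma~\ref{cavity} and compactness they tend to zero uniformly wherever $\delta(i,r)$ does. Lemma~\ref{interp} therefore applies.

\subsubsection{Reduction to a Single Neuron}

It remains to compute $\Phi_n(0,r)$. In the next two lemmas, $g$ denotes any polynomial with nonnegative coefficients and no terms of degree below two. Let $\phi$ map the unit sphere into a Hilbert space, with $(\phi(\vu),\phi(\vv))=g(\vu^\top\vv)$. Let $\vf$ be uniform on the sphere, and let $G$ and $\bm z$ be independent standard Gaussian noises. Define
\[
J_n(\lambda,r)=\tfrac1nI\big(\vf;\ \sqrt{\lambda n}\,\phi(\vf)+G,\ \sqrt{rn}\,\vf+\bm z\big).
\]

\begin{lemma}[Single Neuron]\label{single}
Locally uniformly in $(\lambda,r)$,
\[
J_n(\lambda,r)\to J(\lambda,r)=\min_{0\le q<1}\Big\{c(q)+\frac\lambda2\big(g(1)-g(q)\big)+\frac r2(1-q)\Big\}.
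\]
\end{lemma}

The next lemma says that a unit vector cannot correlate better with many neurons together than with one neuron placed in a suitable direction. Write $\bar g=\E g(\vf_1^\top\vf_2)=O(1/n)$.

\begin{lemma}[Interference]\label{interf}
Assume A.1 and A.2, and suppose that all degrees in $g$ are hidden. For each $\eta\in(0,1)$ there is a set $\cV$ of at most $e^{o(n)}$ unit vectors, depending only on $\mF$, such that, uniformly over deterministic $t_l\in[-1,1]$,
\[
\E\sup_{\|\vu\|=1}\Big[\sum_{l=1}^kt_l\big(g(\vf_l^\top\vu)-\bar g\big)-\max_{\vv\in\cV}g(\vv^\top\vu)\Big]_+\le C\eta+o(1).
\]
The constant $C$ depends only on $g$.
\end{lemma}

\begin{proposition}[Decoupling]\label{decouple}
Under A.1--A.4 and A.6, we have $\Phi_n(0,r)\to\E J(rW^2,0)$, where $J$ is defined with the function $g$ of Section~\ref{results}.
\end{proposition}

\subsubsection{Asymptotic Analysis of the Information and Generalization Error}

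We now prove Theorem~\ref{main}. The functions $\Phi_n(0,\cdot)$ are nondecreasing and uniformly Lipschitz, and $\Psi^\dagger(s)\downarrow0$ as $s\to\infty$. The infimum in \eqref{hopf} can thus be restricted to bounded $s$ at an arbitrarily small cost, and we may pass to the limit in it. Insert Proposition~\ref{decouple}, exchange the two infima, and use the concave duality $\inf_{s\ge0}\{\Psi^\dagger(s)+se/2\}=\Psi(e)$. This gives
\begin{equation}\label{limit}
\Phi_n(m,r)\to\cI(\alpha,r):=\inf_{q(\cdot)}\Big\{\E c(q(W))+\tfrac r2\cE(q)+\alpha\Psi(\cE(q))\Big\}.
\end{equation}
The case $r=0$ is the first claim. If $|W|=1$, then $\E J(rW^2,0)=J(r,0)$, so constant functions $q$ suffice.

Now let $\cI$ be differentiable at $\alpha$. If $\bar e$ is a limit point of $\cE(q)$ along a minimizing sequence in \eqref{formula}, then $\Psi(\bar e)$ is a supergradient of $\cI$ at $\alpha$. Hence $\bar e=e^\star$, because $\Psi$ is strictly increasing. Near-minimizers in \eqref{limit} are $O(r)$-minimizers in \eqref{formula}, so
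\[
\cI(\alpha,r)=\cI(\alpha)+re^\star/2+o(r)\qquad(r\downarrow0).
\]

We work with the conditioned prior. By concavity in $r$, the last display gives $\lim_{r\downarrow0}\limsup_n|e(m,r)-e^\star|=0$. By Lemmas~\ref{overlap} and~\ref{conc}, we can choose $r_n\to0$ so slowly that $e(m,r_n)\to e^\star$ and $\delta(m,r_n)\to0$. A learner who also sees $Y_{r_n}$ then has exactly the limiting errors in the theorem. In regression this error is $e(m,r_n)$, and in classification it follows from Lemma~\ref{cavity}.

We next remove $Y_{r_n}$. Put
\[
d(i,r)=N[\Phi_n(i+1,r)-\Phi_n(i,r)]=H(y_{\rm new}\mid\va_{\rm new},\cD_i,Y_r)-H(y_{\rm new}\mid\theta(\va_{\rm new})).
\]
Lemma~\ref{cavity} gives $d(m,r_n)\to\Psi(e^\star)$. Since $d(i,0)$ is nonincreasing in $i$, and \eqref{limit} holds for every $\alpha$, we also have $d(m,0)\to\cI'(\alpha)=\Psi(e^\star)$. Therefore
\begin{equation}\label{pinsker}
I(y_{\rm new};Y_{r_n}\mid\va_{\rm new},\cD_m)=d(m,0)-d(m,r_n)\to0 .
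\end{equation}
By Pinsker's inequality, the predictive laws of $y_{\rm new}$ with and without $Y_{r_n}$ are close in expected total variation. The conditioned and original priors are also close in total variation. The optimal classification error is continuous in this distance. So is the optimal squared error, by clipping the predictor, since $y_{\rm new}^2$ is uniformly integrable by Lemma~\ref{typical}. This proves Theorem~\ref{main}.

\begin{remark}\label{ext}
The theorem also holds for $\vf_j\sim\mathcal N(0,\bm I_n/n)$ if $\sigma$ is almost everywhere continuous with polynomial growth. Let $\theta^\circ$ be the network with normalized columns. Then $\E\|\theta-\theta^\circ\|^2\to0$, which preserves Lemma~\ref{typical}. Proposition~\ref{decouple} is preserved too. Along $\theta_t=\theta^\circ+t(\theta-\theta^\circ)$, the derivative of $\Phi_n(0,r)$ is $r\,\E(\theta_t-\hat\theta_t,\theta-\theta^\circ)=o(1)$ \cite{PV}.

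The theorem also holds when the $w_j$ are unknown and i.i.d.\ on a finite set. Revealing them costs $O(k)=o(N)$ nats, so the argument for \eqref{pinsker} applies to this side information.
\end{remark}

\section{Conclusion}\label{conclusion}

We have determined the optimal generalization error of a wide two-layer network with an unknown hidden layer when the sample size is proportional to the number of parameters. The formula gives the sample size at which learning the features begins to help. Three problems remain open here: the full learning curve at the widths of Theorem~\ref{resonant}, the error attainable in polynomial time, and networks with several wide hidden layers.

\section{Appendix: Technical Details}

\subsection{Proof of Lemma \ref{psi}: Scalar Channel}

Regression is immediate. For classification, let $\beta$ be a Brownian motion, and put $u(t,x)=\E\varphi(x+\beta_\rho-\beta_t)$. For $t<\rho$, this function is smooth, takes values in $(0,1)$, and is not constant in $x$. With $H_b$ the binary entropy,
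\[
\Psi(\rho-t)=\E H_b(u(t,\beta_t))-\E H_b(\varphi(\beta_\rho)).
\]
This is continuous on $[0,\rho]$ by martingale convergence. By It\^o's formula,
\[
\Psi'(\rho-t)=\frac12\,\E\,\frac{u_x^2}{u(1-u)}(t,\beta_t)>0\qquad(0<t<\rho).
\]
The pair $(u,u_x)(t,\beta_t)$ is a martingale, and $(a,b)\mapsto b^2/(a(1-a))$ is convex. So the right side is nondecreasing in $t$, and $\Psi$ is concave.

\subsection{Proof of Lemma \ref{overlap}: Overlap Concentration}

By \eqref{filter}, $-e'(r)=N\,\E\|\mathsf C_r\|_{\rm HS}^2$, so $\int_0^R\E\|\mathsf C_r\|_{\rm HS}^2\,dr\le C/N$. Also,
\[
\big\langle\big((\theta^1,\theta^2)-\|\hat\theta_r\|^2\big)^2\big\rangle=\|\mathsf C_r\|_{\rm HS}^2+2(\hat\theta_r,\mathsf C_r\hat\theta_r).
\]
It therefore suffices to show that $\|\hat\theta_r\|^2$ concentrates.

For $r\le r'\le r+b$, we have $\E\|\hat\theta_{r'}-\hat\theta_r\|^2\le e(r)-e(r+b)$. Integrating the last equation in \eqref{filter} gives
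\[
\E\Big|\|\hat\theta_r\|^2-\frac{2(\log Z_{r+b}-\log Z_r)}{Nb}\Big|\le C\sqrt{e(r)-e(r+b)}+\frac C{\sqrt{Nb}} .
\]
For fixed $b$, the quotient on the left concentrates by hypothesis. The first term on the right has integral at most $C\sqrt{Rb}$ over $[0,R]$. Let $N\to\infty$ and then $b\to0$.

\subsection{Proof of Lemma \ref{interp}: Interpolation}

Replace $\Psi(e)$ by $\eta^{-1}\int_0^\eta\Psi(e+t)\,dt$. This changes $\Psi$, $\Psi^\dagger$ and $\varepsilon$ by at most $\Psi(\eta)-\Psi(0)$. It adds at most a constant multiple of that amount to the bounds below, and it vanishes when $\eta\to0$ at the end. We may thus assume that $\Psi$ is $C^1$ with $S=2\Psi'(0)<\infty$. The infimum in \eqref{hopf} can then be restricted to $s\le S$.

Fix $b>0$ and draw $r_m$ uniformly from $[r,r+b]$. For slopes $s_i\in[0,S]$, define $r_i=r_{i+1}+s_i/N$, and let
\[
D_i=N[\Phi_n(i+1,r_{i+1})-\Phi_n(i,r_i)].
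\]
Concavity in $r$ gives
\begin{equation}\label{step}
-\tfrac{s_i}2e(i,r_{i+1})-\varepsilon(i,r_{i+1})\ \le\ D_i-\Psi(e(i,r_{i+1}))\ \le\ -\tfrac{s_i}2e(i,r_i)+\varepsilon(i,r_{i+1}).
\end{equation}

For the upper bound, take $s_i=s$ for all $i$. Then
\[
D_i\le\Psi^\dagger(s)+\varepsilon(i,r_{i+1})+\tfrac s2[e(i,r_{i+1})-e(i,r_i)].
\]
The last two terms have expectation $o(1)$, uniformly in $i$ and $s$. For the last one, this holds because $e(i,\cdot)$ is bounded and monotone. Summing over $i$ gives the upper bound in \eqref{hopf}, up to an error $Cb$.

For the lower bound, take $s_i=2\Psi'(e(i,r_{i+1}))$. Then \eqref{step} gives $D_i\ge\Psi^\dagger(s_i)-\varepsilon(i,r_{i+1})$. The slope $s_i$ is a nondecreasing function of $r_{i+1}$, so the map $r_{i+1}\mapsto r_i$ does not shrink distances. Each $r_i$ therefore has density at most $1/b$ on a bounded interval, and $\E\varepsilon(i,r_{i+1})=o(1)$ uniformly. Let $\bar s$ be the average of the $s_i$, so that $r_0=r_m+\alpha_n\bar s$. Since $\Psi^\dagger$ is convex,
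\[
\E\Phi_n(m,r_m)\ge\E\big[\Phi_n(0,r_m+\alpha_n\bar s)+\alpha_n\Psi^\dagger(\bar s)\big]-o(1).
\]
Letting $b\to0$ finishes the proof.

\subsection{Proof of Lemma \ref{typical}: Typical Networks}

We use the fourth moment theorems of Nualart--Peccati and Peccati--Tudor \cite[Chapters 5 and 6]{NP}. An element $X$ of a Wiener chaos satisfies $\kappa_4(X)=\E X^4-3(\E X^2)^2\ge0$. If finitely many sequences each lie in a fixed chaos, their covariance matrix converges, and their fourth cumulants tend to zero, then they converge jointly to a centered Gaussian vector.

The degree-$p$ part of $\theta$ is $\theta_p=\mu_pk^{-1/2}\sum_jw_j\xi_j$, where $\xi_j=h_p(\vf_j^\top\cdot)-\E h_p(\vf_j^\top\cdot)$. We have
\[
(\xi_j,\xi_l)=(\vf_j^\top\vf_l)^p-\E(\vf_1^\top\vf_2)^p .
\]
The diagonal terms equal $1-O(1/n)$. The terms with $j<l$ are centered and uncorrelated, with variance at most $1/n$. Hence $\|\theta_p\|^2\to\mu_p^2$ in $L^2$. Together with the tail bound
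\begin{equation}\label{tail}
\E\|\theta_{>D}\|^2\le C\sum_{p>D}\mu_p^2,
\end{equation}
this proves (i).

Given $\va$, the variables $\xi_j(\va)$ are i.i.d.\ and centered. Since $\vf_1^\top\vf_2\to0$,
\[
\E\xi_1(\va)^2\xi_2(\va)^2\le\E h_p(\vf_1^\top\va)^2h_p(\vf_2^\top\va)^2\to1 .
\]
Assumption A.3 gives $k^{-2}\sum_jw_j^4\to0$, so $\limsup\E\theta_p(\va)^4\le3\mu_p^4$. Thus $\E\kappa_4(\theta_p)\to0$, where the cumulant is taken over $\va$.

Choose $\eta_n\to0$ slowly. Let $\cS_n$ be the set on which $|\|\theta\|^2-\rho|\le\eta_n$ and, for all $p\le1/\eta_n$, both $|\|\theta_p\|^2-\mu_p^2|\le\eta_n$ and $\kappa_4(\theta_p)\le\eta_n$. On this set, $\|\theta_{>D}\|^2\to\sum_{p>D}\mu_p^2$ uniformly. Given $\theta^1,\dots,\theta^L\in\cS_n$, pass to a subsequence along which all the inner products $(\theta_p^a,\theta_p^b)$ converge. Apply the cited theorem to the degrees $p\le D$, and let $D\to\infty$. This proves (ii).

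For unit vectors, $\|h_p(\vf^\top\cdot)-h_p(\vf'^\top\cdot)\|^2\le p\|\vf-\vf'\|^2$. By the triangle and Cauchy--Schwarz inequalities, $\mF\mapsto\theta_{\le D}$ is $C\sqrt D$-Lipschitz in the Frobenius norm. The Poincar\'e inequality on a product of unit spheres gives $\operatorname{Var}K(\theta_{\le D})\le CD/n$. With \eqref{tail}, this proves (iii).

\subsection{Proof of Lemma \ref{conc}: Free Energy Concentration}

Write $\theta^0$ for the true network, and $p(y\mid t)$ for the label density. Removing sample $l$ changes $\log Z_r$ by $\log u(y_l)$, where $u$ is the conditional density of $y_l$ given $\va_l$ and all other observations. This density is bounded, and $\E y_l^2\le C$. Splitting according to whether $u(y)\ge e^{-|y|}$ gives $\E\log^2u(y_l)\le C$. Also, $\log Z_r$ is $C\sqrt N$-Lipschitz in the standardized noise of $Y_r$. The Efron--Stein and Gaussian Poincar\'e inequalities give
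\[
\E\operatorname{Var}(\log Z_r\mid\theta^0)\le CN .
\]

Keep the function $Z_r$ fixed, and define $K(\theta^0)=N^{-1}\E[\log Z_r\mid\theta^0]$ for every $\theta^0$ in a ball of $\cH$ that contains $\cS_n$. By Lemma~\ref{typical}(iii), it suffices to show that $K$ is $C$-Lipschitz, since it then extends to $\cH$ with the same constant. The dependence through $Y_r$ is $Cr$-Lipschitz, because the prior is bounded.

In regression, the derivative through the labels in a direction $\zeta$ is
\[
\frac1{N\Delta^2}\sum_{l\le i}\E\big[\zeta(\va_l)\langle\theta^1(\va_l)-y_l\rangle\big].
\]
Let $X=(\theta^1(\va_l)-y_l)^2$, and let $\langle\cdot\rangle_{-l}$ omit sample $l$. That sample reweights the posterior by a decreasing function of $X$, so $\E\langle X\rangle\le\E\langle X\rangle_{-l}\le C$. The derivative is therefore at most $C\|\zeta\|$.

In classification, suppose first that $\varphi$ is Lipschitz and bounded away from $0$ and $1$. Moving $\theta^0$ by $\zeta$ changes at most $Cm\|\zeta\|$ labels on average under the natural coupling. Each change moves $\log Z_r$ by at most $C$, so $K$ is Lipschitz.

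For general $\varphi$, choose such a function $\tilde\varphi$ with $\E|\varphi-\tilde\varphi|(\sqrt\rho\,V)<\eta<1/2$. By Lemma~\ref{typical}(ii), for large $n$ the label vectors $\bm y$ and $\tilde{\bm y}$ of the two models can be coupled so that each label differs with probability at most $\eta$. Given the inputs and $Y_r$, Bayes' rule gives $Z_r/\tilde Z_r=\mathbb P(\bm y\mid\tilde{\bm y})/\mathbb P(\tilde{\bm y}\mid\bm y)$. Hence
\[
\E|\log Z_r-\log\tilde Z_r|\le H(\bm y\mid\tilde{\bm y})+H(\tilde{\bm y}\mid\bm y)\le2mH_b(\eta).
\]
Let $\eta\to0$.

\subsection{Proof of Lemma \ref{cavity}: One More Sample}

The predictive density of a new label is $u(y)=\langle p(y\mid\theta^1(\va))\rangle$. Its moments are
\[
\E u(y)^L=\E\Big\langle\prod_{a=1}^Lp(y\mid\theta^a(\va))\Big\rangle .
\]
The posterior samples lie in $\cS_n$ and are independent of $\va$. Their Gram matrix converges in probability to the matrix with diagonal entries $\rho$ and off-diagonal entries $\rho-e$. The function $p(y\mid\cdot)$ is bounded and almost everywhere continuous. By Lemma~\ref{typical}(ii), the moments therefore converge to those of $\E_Up(y\mid\sqrt{\rho-e}\,V+\sqrt e\,U)$. These variables are bounded, so $u(y)$ converges in law.

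It follows that $\E[-u(y)\log u(y)]$ converges for each $y$. In classification, sum over the two labels. In regression, integrate over $y$. The region $|y|>R$ contributes $O(1/R)$, because $|u\log u|\le(C+|y|)u+e^{-|y|}$ and $\E y^2\le C$. The entropy $H(y\mid\theta(\va))$ converges by Lemma~\ref{typical}(ii). The difference of the two limits is $\Psi(e)$.

\subsection{Proof of Lemma \ref{single}: Single Neuron}

Use the setting of \eqref{filter} with signal $\vf$, with $N=m=n$, and with data $\sqrt{\lambda t}\,\phi(\vf)+G$ for $t\in[0,n]$. Let $\Phi_n(t,r)$ be the mutual information divided by $n$. The I-MMSE identity gives
\[
n\,\partial_t\Phi_n=\tfrac\lambda2\big(g(1)-\E\langle g(\vf^{1\top}\vf^2)\rangle\big).
\]
Relative to pure noise, $\log Z_r$ is $C\sqrt n$-Lipschitz in the noise. Its conditional law given $\vf$ does not depend on $\vf$, by rotation invariance. So Lemma~\ref{overlap} applies uniformly in $t$. Moreover,
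\[
\int_0^R[e(i,r)-e(i+1,r)]\,dr\le2[\Phi_n(i+1,0)-\Phi_n(i,0)]\le\lambda g(1)/n .
\]
Lemma~\ref{interp} thus applies with $\Psi(e)=\frac\lambda2\big(g(1)-g((1-e)_+)\big)$, which is concave and nondecreasing.

For the initial value, note that $\|\sqrt{rn}\,\vf+\bm z\|^2/n\to1+r$. Laplace's method gives
\[
\Phi_n(0,r)\to r-\max_{|x|<1}\Big\{x\sqrt{r(1+r)}+\tfrac12\log(1-x^2)\Big\}=\tfrac12\log(1+r).
\]
This limit equals $\min_q\{c(q)+r(1-q)/2\}$. Inserting it in \eqref{hopf} and using concave duality yields $J$. The convergence is locally uniform because the functions $J_n$ are uniformly Lipschitz.

\subsection{Proof of Lemma \ref{interf}: Interference}

Since $g$ has nonnegative coefficients and degrees at least two, $\sum_lg(|x_l|)\le g(\|\bm x\|)$ for every vector $\bm x$. Suppose that a set $T$ of columns has operator norm at most $1+\eta$. Let $P_T$ project on their span, and let $\cV_T$ be an $\eta$-net of the unit sphere of that span. Then, for every unit vector $\vu$,
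\begin{equation}\label{merge}
\sum_{l\in T}g(|\vf_l^\top\vu|)\le g\big((1+\eta)\|P_T\vu\|\big)\le\max_{\vv\in\cV_T}g(\vv^\top\vu)+C\eta .
\end{equation}
The exceptional events below have probability smaller than any power of $1/n$. They can be ignored, because the supremum in the lemma is at most $Ck$.

Suppose first that $k=o(n)$. Then $k\bar g\to0$, and $\|\mF\|_{\rm op}\le1+\eta$ outside an exceptional event. Take $T=\{1,\dots,k\}$ in \eqref{merge}. The net has at most $(3/\eta)^k=e^{o(n)}$ points.

Otherwise, every degree in $g$ is at least three. Let $[x]$ be $x$ clipped to $[-\eta,\eta]$, and split $g(x)$ into $g([x])$ and a remainder. The remainder is at most $g(|x|)1_{|x|>\eta}$ in absolute value, and its mean at $x=\vf_l^\top\vu$ is exponentially small in $n$.

Outside an exceptional event, distinct columns have inner products at most $n^{-1/3}$ in absolute value. Then any $L=\lceil5/\eta^2\rceil$ columns have operator norm at most $1+\eta$, so fewer than $L$ columns can satisfy $|\vf_l^\top\vu|>\eta$. Let $\cV$ be the union of the nets $\cV_T$ over all $T$ of size $L$. It has polynomially many points, and \eqref{merge} bounds the sum of the remainders.

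It remains to bound, for each degree $p$ in $g$, the process
\[
X_{\vu}=\sum_lt_l\big([\vf_l^\top\vu]^p-\E[\vf_l^\top\vu]^p\big).
\]
Put $x=\vf^\top\vu$, $x'=\vf^\top\vu'$ and $M=\max(|x|,|x'|)$. For every integer $j\ge2$,
\[
\big|[x]^p-[x']^p\big|^j\le p^j\eta^{j-2}M^{j+2p-4}|x-x'|^j .
\]
The vector $\sqrt n\,\vf$ is sub-Gaussian, so the expectation of this quantity is at most
\[
j!\,\frac{C\|\vu-\vu'\|^2}{n^p}\Big(\frac{C\eta\|\vu-\vu'\|}n\Big)^{j-2}.
\]
Thus $X_{\vu}-X_{\vu'}$ satisfies Bernstein's condition with variance factor $v\|\vu-\vu'\|^2$ and scale $b\|\vu-\vu'\|$, where $v=Ck/n^p$ and $b=C\eta/n$. For such a process on the unit sphere, chaining bounds the expected oscillation by $C(\sqrt{vn}+bn)$ \cite[Section 13.1]{BLM}. At a fixed point, $\E X_{\vu}^2\le Ck/n^p$. Hence
\[
\E\sup_{\vu}|X_{\vu}|\le C\big(\sqrt{k/n^{p-1}}+\eta\big)=C\eta+o(1).
\]

\subsection{Proof of Proposition \ref{decouple}: Decoupling}

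The components of $Y_r$ of different degrees are independent given $\theta$. Discarding some of them can only lower the information, and it lowers it by at most the information that they carry alone. A degree with $n^p=o(N)$ carries at most $\frac{n^p}2\log(1+CN/n^p)=o(N)$. By \eqref{tail}, the degrees above $D$ carry at most $CN\sum_{p>D}\mu_p^2$. Since $J$ is continuous under truncation of $g$, we may assume that $\sigma$ is a polynomial with only hidden degrees.

Put $\phi(\vf)=\sigma(\vf^\top\cdot)$ and $b_j=\sqrt{rn}\,w_j$. The observation is equivalent to
\[
Y=\sum_jb_j\big(\phi(\vf_j)-\E\phi(\vf_j)\big)+G .
\]
Order the neurons so that $|w_1|\ge|w_2|\ge\cdots$. By the chain rule, $I(\mF;Y)=\sum_jI_j$, where $I_j=I(\vf_j;Y\mid\vf_1,\dots,\vf_{j-1})$. The columns are independent, so revealing the later ones can only increase $I_j$. Therefore
\begin{equation}\label{upper}
0\le I_j\le nJ_n(rw_j^2,0)\le Cnw_j^2 .
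\end{equation}

For the reverse bound, fix $A$ and suppose that $0<|w_j|\le A$. Let $Y^{(j)}$ be $Y$ with the first $j-1$ terms removed, and set
\[
T(\vu)=b_j(Y^{(j)},\phi(\vu))=b_j(G,\phi(\vu))+b_j^2\sum_{l\ge j}\frac{w_l}{w_j}\big(g(\vf_l^\top\vu)-\bar g\big).
\]
With $d\vu$ the uniform probability measure on the sphere, the variational formula for relative entropy gives
\[
I_j\ge\E T(\vf_j)-\E\log\int e^{T(\vu)}d\vu,\qquad \E T(\vf_j)=b_j^2\big(g(1)-\bar g\big).
\]
Define
\[
\Lambda(\vv)=\log\int\exp\big(b_j(G,\phi(\vu))+b_j^2g(\vv^\top\vu)\big)\,d\vu .
\]
For every fixed unit vector $\vv$, we have $\E\Lambda(\vv)=b_j^2g(1)-nJ_n(rw_j^2,0)$. Also, $\Lambda(\vv)$ is $C\sqrt n$-Lipschitz in $G$.

The ordering ensures that $|w_l/w_j|\le1$ for $l\ge j$, so Lemma~\ref{interf} applies. Its set $\cV$ is independent of $G$. By Gaussian concentration,
\begin{align*}
\E\log\int e^{T(\vu)}d\vu&\le\E\max_{\vv\in\cV}\Lambda(\vv)+Cn\eta+o(n)\\
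&\le b_j^2g(1)-nJ_n(rw_j^2,0)+Cn\eta+o(n).
\end{align*}
Thus $I_j\ge nJ_n(rw_j^2,0)-Cn\eta-o(n)$, uniformly over these $j$. Sum over $j$ and apply Lemma~\ref{single}. Then let $\eta\to0$ and $A\to\infty$. The neurons with $|w_j|>A$ are negligible by \eqref{upper} and A.3.

\subsection{Proof of Theorem \ref{resonant}: Exceptional Widths}

For (a), discarding degree $p_0$ lowers $\Phi_n(0,r)$, and Proposition~\ref{decouple} applies to what remains. The upper bound \eqref{upper} does not require the retained degrees to be hidden, so it holds with $p_0$ included. Insert these two bounds in \eqref{hopf}.

For (b), we claim that, uniformly for $r\le\alpha_n/\Delta^2$,
\begin{equation}\label{claim}
\Phi_n(0,r)=\Phi_n^{\rm quad}(0,r)+r\tau/2+o(1).
\end{equation}
As before, we may discard degree one and truncate at degree $D$. Let $Y$ be the remaining observation, and put $g_3(q)=\sum_{3\le p\le D}\mu_p^2q^p$. By the chain rule and the I-MMSE identity, it suffices to show that $\E\|\E[\theta_{\ge3}\mid Y]\|^2\to0$.

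Let $\mF'$ be a posterior sample. It has the prior law, so Lemma~\ref{interf} applies to it and gives a set $\cV'$. Then
\begin{align*}
\E\|\E[\theta_{\ge3}\mid Y]\|^2&=\frac1k\sum_{j,l}w_jw_l\,\E\big[g_3(\vf_l'^\top\vf_j)-\bar g_3\big]\\
&\le\frac Ck\sum_jM_j+C\eta+o(1),
\end{align*}
where $M_j=\E\max_{\vv\in\cV'}|\vv^\top\vf_j|$.

Fix $j$. Let $O$ consist of $Y$, the other columns of $\mF$, and the independent randomness used to draw $\mF'$. As an observation of $\vf_j$, this is the single-neuron channel with $\lambda=rw_j^2$ and $g(q)=\mu_2^2q^2+g_3(q)$. The hypothesis keeps $2\lambda g(1)$ bounded away from one. Since $c(q)\ge q^2/4$ and $g(q)\le g(1)q^2$, Lemma~\ref{single} gives
\[
I(\vf_j;Y'\mid O)\ge n(b/2-Cb^2)-o(n),\qquad Y'=\sqrt{bn}\,\vf_j+\bm z .
\]

Let $L$ record the vector and the sign that attain the maximum in $M_j$. Its entropy given $O$ is $o(n)$. Given $(O,L)$, the vector $\vf_j$ can be estimated with mean squared error at most $1-M_j^2$. Hence
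\[
I(\vf_j;Y'\mid O)\le o(n)+I(\vf_j;Y'\mid O,L)\le o(n)+\tfrac{bn}2(1-M_j^2).
\]
So $M_j^2\le Cb+o(1)$ uniformly in $j$. Letting $b\to0$ and $\eta\to0$ proves \eqref{claim}.

In regression, \eqref{hopf} may be written with $\Psi^\dagger(s)=\frac12(\Delta^2s-1-\log(\Delta^2s))$ and $s\le1/\Delta^2$. Adding $s\tau/2$ to this function gives the same function for noise variance $\Delta^2+\tau$, plus $\frac12\log(1+\tau/\Delta^2)$. The new function increases for $s\ge1/(\Delta^2+\tau)$, so the range of $s$ can be reduced accordingly. Applying Proposition~\ref{equiv} to both networks proves (b).

\end{document}
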